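\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spec}{\mathrm{Spec}}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[theor]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[theor]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Zero-cycles on a rationally connected variety\\ over its function field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that the Chow group of zero-cycles on a smooth complex rationally connected variety over its own function field need not be finitely generated. For a certain conic bundle over $\P^4$, the group is the direct sum of $\Z$ and infinitely many copies of $\Z/2$. Analogous examples are given for all primes. Modulo a prime, the ring of birational self-correspondences of any smooth complex projective variety is embedded into that of a unirational variety.
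\end{abstract}

\section{Introduction}

How far can a rationally connected variety be from a rational one, as seen by zero-cycles? Let $X$ be a smooth complex projective variety. The group
$$
R(X)=CH_0(X_{\C(X)})
$$
is a stable birational invariant of $X$. It is a ring under composition of correspondences, namely the endomorphism ring of the birational motive of $X$ in the sense of B.\,Kahn and R.\,Sujatha \cite{KS}. We have $R(X)=\Z\oplus R_0(X)$, where $R_0(X)$ consists of classes of degree zero. The group $R_0(X)$ vanishes exactly when $X$ has an integral decomposition of the diagonal; in particular, it vanishes if $X$ is stably rational.

Suppose that $CH_0(X)=\Z$, for example, that $X$ is rationally connected. By S.\,Bloch and V.\,Srinivas \cite{BS}, the group $R_0(X)$ is then killed by a positive integer. Thus the reduced birational motive of $X$ is a torsion object, and its endomorphism ring is $R_0(X)$. The problem considered here is whether this ring is always {\it finite}.

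For surfaces the answer is positive: B.\,Kahn \cite{Kah} embedded $R_0(X)$ into a finite group built from the torsion in cohomology (see also \cite{SY}). As far as we know, the problem has been open in all higher dimensions. Some other birational invariants of rationally connected varieties are known to be small. The Griffiths group vanishes in codimension two by \cite{BS}, and for one-cycles by recent results of W.\,Hu and P.\,Wu \cite{HW} and of Z.\,Tian and Z.\,Xu \cite{TX}.

There are also results in the opposite direction. J.\,C.\,Ottem \cite{Ott} found a rationally connected threefold for which $R_0(X)$ contains a non-zero class represented by a homologically trivial cycle. J.\,Lange \cite{Lan} found a conic bundle over $\P^4$ with a non-zero Griffiths group in codimension three. For a unirational variety over $\Q(t)$, the set of $R$-equivalence classes of points can be infinite, by J.\,Koll\'ar \cite{Kol}. Finally, Chow groups modulo a prime of abelian varieties can be infinite, by C.\,Schoen \cite{Sch02}, B.\,Totaro \cite{Tot}, and H.\,Diaz \cite{Dia}, and S.\,Schreieder \cite{Sr25} deduced from this that Griffiths groups can have infinite torsion. The varieties in these last examples carry non-zero holomorphic forms, so that $CH_0(X)\ne\Z$ for them.

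We give a negative answer to the problem. For every prime $\ell$, we construct a rationally connected variety $X$ of dimension $\ell+3$ such that
$$
CH_0(X_{\C(X)})\cong\Z\oplus\bigoplus_{i=1}^{\infty}\Z/\ell
$$
(Theorem~\ref{theor-main}). For $\ell=2$, this is a conic bundle over $\P^4$. Moreover, unirational varieties turn out to be as complicated as arbitrary ones: for {\it every} smooth complex projective variety $Y$, the ring $R(Y)/\ell$ has a non-unital embedding into $R(W)/\ell$ for some unirational $W$ (Theorem~\ref{theor-univ}).

Products with projective spaces give examples in all dimensions starting from five. Two dimensions are not settled by our method.

\begin{quest}
Is $R_0(X)$ finite for rationally connected varieties of dimension three or four?
\end{quest}

Let us describe the argument. The theorem of Diaz provides a surface $Y$ with infinite $R(Y)/\ell$ and with a rational quotient $Y/G$ by a finite group. Of course, the correspondences are lost on $Y/G$. We pass instead to $(V\times Y)/G$, where $V$ is rationally connected and has many Brauer classes, which are permuted freely by $G$. Pairing with a Brauer class sends zero-cycles on $V\times Y$ to zero-cycles on $Y$ with coefficients in Galois cohomology. Under this pairing, different terms of a sum over the group acquire different coefficients, and each term can be recovered by a specialization followed by two residues.

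Several ingredients come from earlier work. Unramified classes are obtained by splitting a sum of symbols with disjoint ramification, as in \cite{AM} and \cite{CTO}. Their non-vanishing is proved by degenerating to a fibration with a section, as in \cite{Sr19}. The idea of proving injectivity of an exterior product by degenerating one of the factors goes back to C.\,Schoen \cite{Sch00} and O.\,Gabber (appendix to \cite{CT}), and is central in \cite{Sr25}. The use of Chow groups with coefficients as a target for invariants of zero-cycles is taken from A.\,Merkurjev \cite{Mer}. Weil restriction was used to replace the base of a fibration by a rational one in \cite{Wit}.

Sections~\ref{subsection-corr}--\ref{subsection-modl} collect what we need about correspondences, cycle modules, and Chow groups modulo $\ell$. Sections~\ref{subsection-pairing} and~\ref{subsection-Weil} treat two general constructions: the pairing with a Brauer class and the Weil restriction. The variety $V$ is defined in Section~\ref{subsection-SB}, which also contains the key independence statement (Proposition~\ref{prop-indep}). The two theorems are proved in Sections~\ref{subsection-quotient} and~\ref{subsection-univ}, and Section~\ref{subsection-conseq} applies them to Griffiths groups.

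\section{Preliminary results}

All fields have characteristic zero, and $\ell$ is a fixed prime. For an abelian group $A$, we write $A/\ell$ for $A/\ell A$. Unless otherwise stated, a variety is smooth, projective, connected, and defined over an algebraically closed field. A {\it model} of a function field is a variety with this function field.

\subsection{Facts on birational correspondences}\label{subsection-corr}

For varieties $X$ and $Y$ over $k$, put
$$
\Corr(X,Y)=CH_0(Y_{k(X)}),\qquad R(X)=\Corr(X,X).
$$
By the localization sequence, $\Corr(X,Y)$ is the quotient of $CH^{\dim Y}(X\times Y)$ by the classes of subvarieties that do not dominate $X$. Composition and exterior product of correspondences descend to these quotients and define an additive tensor category (see \cite[Section 2]{KS}). We denote the exterior product by $\otimes$. For every field $F\supset k$, an element $\Gamma\in\Corr(X,Y)$ induces a homomorphism
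$$
\Gamma_*:CH_0(X_F)\to CH_0(Y_F),
$$
and $\Gamma\circ\Gamma'=\Gamma_*(\Gamma')$. Stably birational varieties are isomorphic in this category.

All compositions below are computed by the following rule. Suppose that over a dense open subset $U\subset X$, the class $\Gamma$ is given by a finite \'etale morphism $Z\to U$ and a morphism $\varphi:Z\to Y$. Then for any point $x\in U(F)$, we have
\begin{equation}\label{eq-fibre}
\Gamma_*[x]=\varphi_*[Z_x].
\end{equation}
Indeed, the left hand side is the Gysin fibre at $x$ of a cycle that represents $\Gamma$, and this depends only on the restriction of the cycle to $U\times Y$.

In particular, a rational map $X\dashrightarrow Y$ defines an element of $\Corr(X,Y)$, and this agrees with composition of maps whenever the latter is defined. If $\pi:X\dashrightarrow Y$ is dominant and generically finite, then $\Spec\,k(X)$ is a closed point of $X_{k(Y)}$; denote its class by $\pi^t\in\Corr(Y,X)$. We have $\pi\circ\pi^t=\deg(\pi)$. If $k(X)/k(Y)$ is Galois, and $G$ is the corresponding group of birational automorphisms of $X$, then \eqref{eq-fibre} gives
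\begin{equation}\label{eq-Galois}
\pi^t\circ\pi=\sum_{g\in G}g.
\end{equation}

\begin{rmk}\label{rmk-countable}
The group $\Corr(X,Y)/\ell$ is at most countable. Indeed, cycles on $X\times Y$ modulo algebraic equivalence form a countable group, and algebraically trivial classes form a divisible group.
\end{rmk}

\subsection{Facts on cycle modules}\label{subsection-modules}

Let $k$ be an algebraically closed field. Fix a primitive $\ell$-th root of unity in $k$. For a field $F\supset k$, put $H^n(F)=H^n(F,\Z/\ell)$, so that $H^2(F)=\Br(F)[\ell]$. We use the notation $\{a_1,\ldots,a_n\}$ both for a symbol in the Milnor $K$-group $K^M_n(F)$ and for its image in $H^n(F)$.

Given a variety $Y$ over $k$, put
$$
M_n(F)=\mathrm{Coker}\Bigl(\bigoplus_{\xi\in (Y_F)_{(1)}}H^{n+1}(F(\xi))
\stackrel{\partial}\longrightarrow\bigoplus_{y\in (Y_F)_{(0)}}H^n(F(y))\Bigr),
$$
where $(Y_F)_{(i)}$ is the set of points of dimension $i$ and $\partial$ is given by residues. These groups are killed by $\ell$, commute with filtered unions of fields, and form a graded $K^M_*(F)$-module. Note that $M_0(F)=CH_0(Y_F)/\ell$.

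By \cite[Theorem 7.3]{Ros}, the functor $M_*$ is a cycle module on finitely generated extensions of $k$. We need the following part of this structure. Call a discrete valuation $\nu$ of such an extension $F$ {\it geometric} if it is defined by a prime divisor on a normal integral scheme of finite type over $k$ with function field $F$. Let $\kappa(\nu)$ be its residue field. There are a residue map and a specialization map
$$
\partial_\nu:M_n(F)\to M_{n-1}(\kappa(\nu)),\qquad s_\nu:M_n(F)\to M_n(\kappa(\nu)),
$$
the second of which depends on a uniformizer. Suppose that $\nu$ is trivial on an intermediate field $k\subset E\subset F$, and let $c\in M_0(E)$. By the same letter denote the images of $c$ over $F$ and over $\kappa(\nu)$. By the rules R3c--R3f in \cite[Section 1]{Ros}, we have
\begin{equation}\label{eq-rules}
\partial_\nu(a\cdot c)=\partial_\nu(a)\cdot c,\qquad
s_\nu(\{u_1,\ldots,u_n\}\cdot c)=\{\bar u_1,\ldots,\bar u_n\}\cdot c
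\end{equation}
for all $a\in K^M_n(F)$ and all $\nu$-units $u_i$.

\begin{lemma}\label{lemma-const}
For a variety $T$ over $k$ and a finitely generated extension $L/k$, the map $M_0(k(T))\to M_0(L(T))$ is injective.
\end{lemma}
\begin{proof}
Choose smooth integral $k$-schemes $S_0\supset S_1\supset\ldots\supset S_m=\Spec(k)$ such that $k(S_0)=L$ and each $S_{i+1}$ is a divisor in $S_i$. The divisors $S_{i+1}\times T\subset S_i\times T$ define valuations that are trivial on $k(T)$. By \eqref{eq-rules}, the composition of the corresponding specialization maps is a left inverse to the map in question.
\end{proof}

\subsection{Facts on Chow groups modulo $\ell$}\label{subsection-modl}

Our only source of infinite groups is the following theorem of Diaz \cite{Dia}.

\begin{theor}\label{theor-Diaz}
For very general complex elliptic curves $E_1,E_2,E_3$ and every prime $\ell$, the group $CH^2(E_1\times E_2\times E_3)/\ell$ is infinite.
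\end{theor}

\begin{lemma}\label{lemma-surface}
There is a complex surface $Y$ with a faithful action of $G=(\Z/2)^2$ such that $Y/G\cong\P^1\times\P^1$ and $R(Y)/\ell$ is infinite.
\end{lemma}
\begin{proof}
Take the curves from Theorem~\ref{theor-Diaz} and put $S=E_1\times E_2$. The kernel of the surjection $CH^2(E_3\times S)\to\Corr(E_3,S)$ is generated by divisors in the fibres over $E_3$, so it is a quotient of $\Pic(E_3)\otimes\Pic(S)$. This group is finite modulo $\ell$. Hence $\Corr(E_3,S)/\ell$ is infinite.

Choose $n\ge2$ prime to $\ell$. There is a curve $D$ of genus two with morphisms $f_1:D\to E_1$ and $f_3:D\to E_3$ of degree $n$. We recall the construction from \cite{FK}. Let $J$ be the quotient of $E_1\times E_3$ by the graph of an isomorphism $E_1[n]\to E_3[n]$ that inverts the Weil pairing. Then $n$ times the product polarization descends to a principal polarization on $J$. The curves $E_1$ and $E_3$ embed into $J$ and have degree $n$ there. As they are not isogenous, they are the only elliptic subgroups of $J$. Thus $J$ has no elliptic subgroup of degree one, and its theta divisor $D$ is a smooth curve of genus two. The projections of $D$ to $J/E_3\cong E_1$ and $J/E_1\cong E_3$ have degree $n$.

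Put $Y=D\times E_2$, and let $G$ be generated by the hyperelliptic involution of $D$ and the involution $-1$ of $E_2$. Consider the morphisms
$$
a=f_3\circ\mathrm{pr}_D:Y\to E_3,\qquad b=f_1\times\mathrm{id}:Y\to S,\qquad
\sigma=(\mathrm{id},0):D\to Y.
$$
For $c\in\Corr(E_3,S)$, we have
$$
b\circ(b^t\circ c\circ a)\circ\sigma\circ f_3^t=n^2c.
$$
Therefore $c\mapsto b^t\circ c\circ a$ embeds $\Corr(E_3,S)/\ell$ into $R(Y)/\ell$.
\end{proof}

\section{General constructions}

\subsection{Pairing with a Brauer class}\label{subsection-pairing}

Let $k\subset\C$ be an algebraically closed subfield, and let $Y$ and $M_*$ be as in Section~\ref{subsection-modules}. We keep the notation $Y$ for $Y_{\C}$. Let $V$ be a complex variety and let $\alpha\in\Br(V)[\ell]$. A point $v\in V(F)$ with values in a field $F\supset\C$ gives a class $\alpha(v)\in H^2(F)$.

\begin{lemma}\label{lemma-pairing}
For every field $F\supset\C$, there is a homomorphism
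$$
\lambda_\alpha:CH_0((V\times Y)_F)/\ell\to M_2(F)
$$
with the following property: if $v\in V(F)$, $\alpha(v)=\{a,b\}$, and $c\in CH_0(Y_F)$, then $\lambda_\alpha(v\times c)=\{a,b\}\cdot c$.
\end{lemma}
\begin{proof}
A closed point $z$ of $(V\times Y)_F$ defines a point $v_z\in V(F(z))$ and a closed point $y$ of $Y_F$. Let $\lambda_\alpha(z)$ be the corestriction of $\alpha(v_z)$ from $F(z)$ to $F(y)$, placed at $y$. We extend this to zero-cycles by linearity. The required property holds on the level of cycles, so it remains to check rational equivalence.

Let $D$ be a normal proper integral curve over $F$ with a finite morphism to $(V\times Y)_F$, and let $f\in F(D)^*$. Denote by $\alpha_D\in\Br(D)[\ell]$ the pull-back of $\alpha$. The residue of $\{f\}\cup\alpha_D\in H^3(F(D))$ at a closed point $z\in D$ equals $\mathrm{ord}_z(f)\,\alpha_D(z)$. Thus $\lambda_\alpha$ sends the image of $\mathrm{div}(f)$ to the push-forward of $\partial(\{f\}\cup\alpha_D)$ along the proper morphism $D\to Y_F$. Proper push-forward commutes with $\partial$ by \cite[Proposition 4.6]{Ros}; when $D$ is contracted to a point, this is the reciprocity law. Hence the result is zero in $M_2(F)$.
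\end{proof}

We apply the lemma to $F=\C(V\times Y)$, so that $\lambda_\alpha$ is defined on $R(V\times Y)/\ell$. If $u:V\dashrightarrow V$ is a rational map and $c\in R(Y)$, then $u\otimes c$ is the zero-cycle $u(\eta)\times c$, where $\eta\in V(F)$ is the generic point of $V$. Consequently, whenever $u^*\alpha\in H^2(\C(V))$ is given by a symbol, we have
\begin{equation}\label{eq-pairing}
\lambda_\alpha(u\otimes c)=u^*\alpha\cdot c.
\end{equation}
For a constant map $u$, this is zero because $\Br(\C)=0$.

\subsection{Weil restriction}\label{subsection-Weil}

This section is needed only in Section~\ref{subsection-univ}. Let $V$ be a complex variety, let $e_0\in R(V)$ be the class of the constant map to a point $v_0$, and put $e=1-e_0$. Then $e_0$ and $e$ are orthogonal idempotents. The next statement says that the reduced birational motive of a unirational variety, tensored with the motive of any variety, is a direct summand of the motive of a unirational variety.

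\begin{prop}\label{prop-Weil}
Let $V$ and $Y$ be complex varieties with $V$ unirational. Then there are a unirational variety $W$ and correspondences $i\in\Corr(V\times Y,W)$ and $r\in\Corr(W,V\times Y)$ such that for all $c\in R(Y)$, we have
$$
(e\otimes c)\circ r\circ i=e\otimes c.
$$
\end{prop}
\begin{proof}
Choose a finite surjective morphism $f:Y\to\P^n$, and let $m$ be its degree. Let $U\subset\P^n$ be a dense open subset such that $Y_U=f^{-1}(U)$ is \'etale over $U$. Let $W_U$ be the Weil restriction of the $Y_U$-scheme $V\times Y_U$ to $U$. A geometric point of $W_U$ is a pair $(u,\phi)$, where $u\in U$ and $\phi$ is a map $f^{-1}(u)\to V$. The morphism $W_U\to U$ is smooth and projective with fibres $V^m$. Let $W$ be a smooth projective compactification of $W_U$. A dominant rational map $\mathbb{A}^N\dashrightarrow V$ induces a dominant rational map to $W$ from the Weil restriction of $\mathbb{A}^N\times Y_U$, which is a vector bundle over $U$. Hence $W$ is unirational.

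Define $r$ by the finite \'etale cover $W_U\times_UY_U\to W_U$ and the evaluation morphism
$$
W_U\times_UY_U\to V\times Y,\qquad (u,\phi,y)\mapsto(\phi(y),y).
$$
Write $Y_U\times_UY_U=Y_U\sqcup Y'$, where the first part is the diagonal. Using this decomposition, define a morphism $i:V\times Y_U\to W_U$ by sending $(v,y)$ to $(f(y),\phi)$, where $\phi(y)=v$ and $\phi(y')=v_0$ for $y'\ne y$. By \eqref{eq-fibre}, we get
$$
r\circ i=1+e_0\otimes\psi,
$$
where $\psi\in R(Y)$ is the class of $Y'$. Since $e\circ e_0=0$, the statement follows.
\end{proof}

\section{Correspondences on rationally connected varieties}

\subsection{Severi--Brauer construction}\label{subsection-SB}

Let $k\subset\C$ be a countable algebraically closed subfield, and choose $t\in\C$ transcendental over $k$. Put $B=\P^2$ and let $H\subset\mathrm{PGL}_3(k)$ be a finite subgroup.

Choose independent linear forms $l_0,l_1,l_2$ over $k$, and consider the triangle $\Delta=\{l_0l_1l_2=0\}\subset B$. For a general choice, no two of the triangles $h^{-1}(\Delta)$, $h\in H$, have a common side or a common vertex; we assume this. Put
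$$
l'_i=l_i+t(l_0+l_1+l_2),\qquad \Delta'=\{l'_0l'_1l'_2=0\}.
$$
Then no two of the $2|H|$ triangles $h^{-1}(\Delta)$, $h^{-1}(\Delta')$ have a common side or a common vertex. Indeed, such a coincidence is a polynomial identity in $t$ over $k$. Putting $t=0$, we see that it can occur only between $h^{-1}(\Delta)$ and $h^{-1}(\Delta')$ with the same $h$. This is impossible, since $\Delta'$ passes through no vertex of $\Delta$.

Put $x=l_1/l_0$, $y=l_2/l_0$, $x'=l'_1/l'_0$, $y'=l'_2/l'_0$, and
$$
\alpha_h=\{h^*x,h^*y\},\qquad \alpha'_h=\{h^*x',h^*y'\},\qquad
\beta=\sum_{h\in H}(\alpha_h-\alpha'_h).
$$
The class of $\beta$ in $\Br(\C(B))$ is the restriction of a class $\beta_0\in\Br(\C(B)^H)[\ell]$, namely of the corestriction of $\alpha_1-\alpha'_1$. By the theorem of A.\,J.\,de Jong \cite{dJ}, period equals index over the function field of a complex surface. Hence $\beta_0$ is the class of a Severi--Brauer variety $V_0$ of dimension $\ell-1$ over $\C(B)^H$.

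Let $V$ be a model of the function field of $V_0\times_{\C(B)^H}\C(B)$. It has dimension $\ell+1$. The group $H$ acts birationally on $V$, compatibly with its action on $B$. The class $\beta$ vanishes in $H^2(\C(V))$.

\begin{rmk}\label{rmk-unirat}
If $H$ is trivial, then $V$ is unirational. Indeed, $x$ and $x'$ are projections from two distinct points of the plane, so $\C(B)=\C(x,x')$. The field $\C(x^{1/\ell},x'^{1/\ell})$ is rational and splits $\beta$, so $V_0$ becomes a projective space over it.
\end{rmk}

\begin{lemma}\label{lemma-unram}
The image of each $\alpha_h$ in $H^2(\C(V))$ belongs to $\Br(V)[\ell]$.
\end{lemma}
\begin{proof}
By purity for the Brauer group, it suffices to show that the residue is zero for the valuation $\nu$ of each prime divisor on $V$. Let $p\in B_{\C}$ be the centre of $\nu$.

Consider first the symbol $\{x,y\}$. If $p\notin\Delta$, then $x$ and $y$ are $\nu$-units and the residue is zero. Suppose that $p$ is a closed point of $\Delta$ other than a vertex. Then one of the functions $x$, $y$, $y/x$ is invertible at $p$. As $-1$ is an $\ell$-th power, we have $\{x,y\}=\{x,y/x\}$ in $H^2(\C(B))$. So in each case the symbol equals $\pm\{f,u\}$ with $u$ invertible at $p$. Its residue is $\pm\nu(f)\{u(p)\}$, and this is zero because $u(p)\in\C^*$.

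Thus the residue of $\{x,y\}$ can be non-zero only if $p$ is a vertex of $\Delta$ or the generic point of a side of $\Delta$. The same holds for each of the symbols $\alpha_h$, $\alpha'_h$ and its triangle. By the choice of the triangles, at most one of these $2|H|$ symbols has a non-zero residue at $\nu$. Since $\beta=0$ in $H^2(\C(V))$, none of them does.
\end{proof}

Let $Y$ be a variety over $k$, and let $M_*$ be the corresponding cycle module. We write $R(Y_k)$ for the ring of correspondences over $k$, so that $R(Y_k)/\ell=M_0(k(Y))$.

\begin{prop}\label{prop-indep}
Suppose that elements $c_h\in R(Y_k)/\ell$, $h\in H$, satisfy
\begin{equation}\label{eq-relation}
\sum_{h\in H}\alpha_h\cdot c_h=0
\end{equation}
in $M_2(\C(V\times Y))$. Then $c_h=0$ for all $h$.
\end{prop}
\begin{proof}
First, we descend the relation to a finitely generated field. Let $\mathcal A$ be the central simple algebra over $k(t)(B)$ given by
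$$
\mathcal A=\bigotimes_{h\in H}\Bigl((h^*x,h^*y)_\ell\otimes(h^*x',h^*y')_\ell^{\rm op}\Bigr),
$$
where $(a,b)_\ell$ is the symbol algebra of degree $\ell$. Its class is $\beta$. For a field $K$ with $k(t)\subset K\subset\C$, let $F_K$ be the function field of the Severi--Brauer variety of $\mathcal A$ over $K(B\times Y)$. Of two Brauer equivalent Severi--Brauer varieties, the one of greater dimension is birational to the product of the other one with a projective space. Hence $\C(V\times Y)$ embeds into $F_{\C}$ over $\C(B\times Y)$, and \eqref{eq-relation} holds in $M_2(F_{\C})$. Therefore it holds in $M_2(F_K)$ for some $K$ that is finitely generated over $k$.

Next, we specialize $t$ to zero. Take a model of $K$ on which $t$ defines a morphism to $\P^1$, and a component of the fibre over zero. Let $\OO_K$ be the local ring at its generic point and let $\kappa$ be the residue field. Let $\OO$ be the local ring of $B\times\Spec(\OO_K)$ at the generic point of the closed fibre. The functions $h^*x$, $h^*y$, $h^*x'$, $h^*y'$ are units in $\OO$, and the reductions of $h^*x'$ and $h^*y'$ are $h^*x$ and $h^*y$. Thus $\mathcal A$ extends to an Azumaya algebra over $\OO$ whose reduction is split. Its Severi--Brauer scheme $\mathcal P$ is smooth over $\OO$, with closed fibre $\P^N_{\kappa(B)}$ for some $N$.

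The closed fibre of $\mathcal P\times_kY$ defines a geometric valuation of $F_K$. It is trivial on $k(Y)$, and its residue field is $L(B\times Y)$, where $L=\kappa(\P^N)$. Applying the specialization map and \eqref{eq-rules}, we find that \eqref{eq-relation} holds in $M_2(L(B\times Y))$.

Finally, we take residues. Fix $h\in H$ and consider the line $\Lambda=\{h^*l_1=0\}\subset B$. It is not a side of $g^{-1}(\Delta)$ for any $g\ne h$ in $H$. Hence the residue of \eqref{eq-relation} along $(\Lambda\times Y)_L$ gives
$$
\{h^*y|_\Lambda\}\cdot c_h=0\quad\mbox{in }M_1(L(\Lambda\times Y)).
$$
The function $h^*y$ is a coordinate on $\Lambda$. The residue at its zero gives $c_h=0$ in $M_0(L(Y))$. By Lemma~\ref{lemma-const}, we have $c_h=0$ in $M_0(k(Y))$.
\end{proof}

\subsection{Quotient construction}\label{subsection-quotient}

\begin{theor}\label{theor-main}
For every prime $\ell$, there are a smooth complex projective rationally connected variety $X$ of dimension $\ell+3$ and a morphism $X\to\P^4$, whose generic fibre is a Severi--Brauer variety, such that
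$$
CH_0(X_{\C(X)})\cong\Z\oplus\bigoplus_{i=1}^{\infty}\Z/\ell.
$$
\end{theor}
\begin{proof}
Take $Y$ and $G$ from Lemma~\ref{lemma-surface}, and choose elements $c_1,c_2,\ldots\in R(Y)$ that are pairwise distinct modulo $\ell$. Let $k\subset\C$ be a countable algebraically closed field over which $Y$, the action of $G$, and all $c_i$ are defined. We regard the $c_i$ as elements of $R(Y_k)$.

Let $H=S_4$ act on $B=\P^2$ through its standard three-dimensional representation; this action is faithful. Identify $G$ with the subgroup of $H$ generated by $(12)$ and $(34)$, and put $h_0=(23)$. The subgroup $h_0Gh_0^{-1}$ is generated by $(13)$ and $(24)$, so it meets $G$ trivially. Therefore the sixteen elements
$$
gh_0g',\qquad g,g'\in G,
$$
are pairwise distinct. Let $V$ be the variety from Section~\ref{subsection-SB} associated with $k$ and $H$. Let $X$ be a model of the field $\C(V\times Y)^G$, where $G$ acts diagonally, and let $\pi:V\times Y\dashrightarrow X$ be the quotient map.

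Let us describe the geometry of $X$. The field $\C(B\times Y)^G$ is the function field of a form of $\P^2$ over $\C(Y)^G=\C(\P^1\times\P^1)$. The action on $B$ comes from a linear representation, so this form is trivial by Hilbert's Theorem 90. Thus $\C(B\times Y)^G\cong\C(\P^4)$. This field contains $\C(B)^H$, and $\C(X)$ is the function field of the extension of $V_0$ to it. Hence the model $X$ can be chosen with a morphism to $\P^4$ whose generic fibre $X_\xi$ is a Severi--Brauer variety of dimension $\ell-1$. The base and the general fibre are rationally connected, so $X$ is rationally connected by \cite{GHS}.

We claim that $\ell R_0(X)=0$. The variety $X_\xi$ has a zero-cycle $z$ of degree $\ell$. Over $\C(X)$, it becomes a projective space, which contains the generic point $\delta$ of $X$. Thus $\ell\delta=z$ in $R(X)$. But $z$ comes from $CH_0(X_{\C(\P^4)})=CH_0(X)=\Z$. So $\ell$ times the unit of $R(X)$ equals $\ell$ times a constant map. As a constant map kills zero-cycles of degree zero, the claim follows. By Remark~\ref{rmk-countable}, it remains to prove that $R(X)/\ell$ is infinite.

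For $c\in R(Y_k)$, put
$$
\Gamma(c)=\pi\circ(h_0\otimes c)\circ\pi^t\in R(X).
$$
This is additive in $c$. By \eqref{eq-Galois}, in $R(V\times Y)$ we have
$$
\pi^t\circ\Gamma(c)\circ\pi=\sum_{g,g'\in G}(gh_0g')\otimes(g\circ c\circ g').
$$
Suppose that $\Gamma(c)\in\ell R(X)$. By Lemma~\ref{lemma-unram}, the symbol $\alpha_1=\{x,y\}$ defines a class $\alpha\in\Br(V)[\ell]$, and $h^*\alpha=\alpha_h$ for $h\in H$. Applying $\lambda_\alpha$ and using \eqref{eq-pairing}, we obtain
$$
\sum_{g,g'\in G}\alpha_{gh_0g'}\cdot(g\circ c\circ g')=0\quad\mbox{in }M_2(\C(V\times Y)).
$$
The indices $gh_0g'$ are pairwise distinct, and the coefficient of $\alpha_{h_0}$ is $c$. By Proposition~\ref{prop-indep}, we get $c\in\ell R(Y_k)$. Taking $c=c_i-c_j$, we see that the elements $\Gamma(c_i)$ are pairwise distinct in $R(X)/\ell$.
\end{proof}

\subsection{Unirational construction}\label{subsection-univ}

At the cost of a greater dimension, the surface $Y$ can be replaced by an arbitrary variety, and the resulting variety can be made unirational.

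\begin{theor}\label{theor-univ}
For every smooth complex projective variety $Y$ and every prime $\ell$, there are a smooth complex projective unirational variety $W$ and an injective homomorphism of non-unital rings
$$
R(Y)/\ell\hookrightarrow R(W)/\ell.
$$
\end{theor}
\begin{proof}
By Remark~\ref{rmk-countable}, there is a countable algebraically closed field of definition $k\subset\C$ for $Y$ such that $R(Y_k)\to R(Y)/\ell$ is surjective. Let $V$ be the variety from Section~\ref{subsection-SB} associated with $k$ and the trivial group $H$. It is unirational by Remark~\ref{rmk-unirat}. Take $W$, $i$, and $r$ from Proposition~\ref{prop-Weil} and put
$$
j:R(Y)\to R(W),\qquad j(c)=i\circ(e\otimes c)\circ r.
$$
The map $j$ is additive, and Proposition~\ref{prop-Weil} gives
$$
j(c)\circ j(c')=j(c\circ c'),\qquad (e\otimes1)\circ r\circ j(c)\circ i=e\otimes c.
$$
Suppose that $j(c)\in\ell R(W)$; we may assume that $c$ comes from $R(Y_k)$. Then $e\otimes c$ is divisible by $\ell$ in $R(V\times Y)$. Let $\alpha\in\Br(V)[\ell]$ be the class of $\alpha_1$. By \eqref{eq-pairing}, we have
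$$
0=\lambda_\alpha(e\otimes c)=\lambda_\alpha(1\otimes c)-\lambda_\alpha(e_0\otimes c)=\alpha_1\cdot c.
$$
Hence $c$ is divisible by $\ell$ by Proposition~\ref{prop-indep}.
\end{proof}

Together with Lemma~\ref{lemma-surface}, this gives a unirational variety $W$ with infinite $R_0(W)/\ell$ for every prime $\ell$.

\subsection{Consequences on Griffiths groups}\label{subsection-conseq}

Denote by $\Griff^n$ the group of homologically trivial cycles of codimension $n$ modulo algebraic equivalence. In high dimension, one can make Griffiths groups of a rationally connected variety infinite by blowing up subvarieties. The cycles constructed above are different, as they persist on the square of every stably birational model.

\begin{corol}
Let $X$ be as in Theorem~\ref{theor-main}, and let $X'$ be any smooth projective variety stably birational to $X$. Put $n=\dim X'$. Then homologically trivial cycles on $X'\times X'$ represent infinitely many classes in $R_0(X')$, and the group $\Griff^n(X'\times X')/\ell$ is infinite.
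\end{corol}
\begin{proof}
We have $R(X')\cong R(X)$, so $CH^n(X'\times X')$ maps onto the infinite group $R(X')/\ell$. Cycles modulo homological equivalence form a finitely generated group. Hence the image of the homologically trivial cycles has finite index in $R(X')/\ell$, and so is infinite. These cycles have degree zero over the first factor, which gives the first assertion. Algebraically trivial classes form a divisible group, so the above image is a quotient of $\Griff^n(X'\times X')/\ell$.
\end{proof}

\end{document}
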